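\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\bfz}{{\mathbb Z}}
\newcommand{\Geo}{\operatorname{Geo}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\lk}{\operatorname{lk}}

\newtheorem{fact}{Fact}[section]
\newtheorem{lemma}[fact]{Lemma}
\newtheorem{theorem}[fact]{Theorem}
\newtheorem{corollary}[fact]{Corollary}
\newtheorem{proposition}[fact]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[fact]{Definition}
\newtheorem{problem}[fact]{Problem}
\newtheorem{remark}[fact]{Remark}
\newtheorem{remarks}[fact]{Remarks}

\begin{document}

\title{On contact 3-manifolds with prescribed Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the finite sets which occur as the geography of the Stein
fillings of a contact 3-manifold: a finite set of pairs $(\chi ,\sigma )$
occurs if and only if $\chi +\sigma$ is constant modulo 4 on it. The
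3-manifold can be chosen hyperbolic, with exactly one filling for each
pair. Up to a common shift of $\chi$, the fundamental groups of the
fillings can be prescribed arbitrarily as well. The proof rests on a
union theorem: any two contact 3-manifolds are Stein cobordant to a
third one which has no exact fillings besides those coming from the two.
\end{abstract}

\section{Introduction}
\label{intro}

All 3-manifolds in this paper are closed, connected and oriented unless
stated otherwise, and contact structures are positive and cooriented. An
{\em exact filling\/} of $(Y,\xi )$ is a compact symplectic 4-manifold
$(W,d\alpha )$ whose Liouville vector field points out along $\partial
W$, together with a contactomorphism $(\partial W,\ker \alpha )\to
(Y,\xi )$. The main examples are the {\em Stein fillings}, given by Stein
domains with the field of complex tangencies on the boundary. Two
fillings of $(Y,\xi )$ will be called {\em equivalent\/} if there is a
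diffeomorphism between them which respects the identifications of their
boundaries with $Y$. We often drop $\xi$ from the notation.

\begin{definition}
The {\em geography\/} of $(Y,\xi )$ is the set
$$\Geo (Y,\xi )=\{ (\chi (W),\sigma (W))\mid W \mbox{ is a Stein filling of }
(Y,\xi )\}\subset \bfz ^2 .$$
Using exact fillings instead, we get the set $\Geo _{ex}(Y,\xi )$.
\end{definition}

Stipsicz \cite{S1} asked for a description of the characteristic numbers
of the Stein fillings of a contact 3-manifold. He showed that the
geography is a single point for $T^3$ and for $-\Sigma (2,3,11)$, and
later conjectured that it is always finite \cite{S2}. Baykur and Van
Horn-Morris \cite{BV} found counterexamples, but finiteness does hold for
large classes of contact manifolds, such as planar ones \cite{K, P} and
those with Calabi--Yau or uniruled caps \cite{LMY}. (The fillings
themselves may be infinite in number even in the planar case \cite{B}.)
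In these classes the geography is severely restricted. For a planar
contact structure, for example, $\chi +\sigma$ is the same for all
fillings \cite{W}. The fillings of lens spaces are classified
\cite{Li, ER, CL}, and geographies with at least $n$ points are
constructed in \cite{AEMS}, without an upper bound. This leaves open what
a general answer to Stipsicz's question can look like.

\begin{problem}[The realization problem]\label{prob}
Which subsets of $\bfz ^2$ are geographies of contact 3-manifolds?
\end{problem}

There is one well-known constraint: the residue of $\chi +\sigma$ modulo
4 depends only on the boundary (Lemma~\ref{cong}). Our main result says
that for finite sets there is no other.

\begin{theorem}\label{main}
A nonempty finite set $A\subset \bfz ^2$ is the geography of a contact
3-manifold if and only if $\chi +\sigma$ is constant modulo 4 on $A$. In
this case there is a contact structure $\xi$ on a hyperbolic 3-manifold
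$Y$ such that $\Geo (Y,\xi )=\Geo _{ex}(Y,\xi )=A$ and each point of $A$
is realized by exactly one filling, up to diffeomorphism.
\end{theorem}

\noindent
The fundamental groups of the fillings, and hence their first Betti
numbers, are just as unconstrained.

\begin{theorem}\label{groups}
Let $G_1,\ldots ,G_k$ be finitely presented groups, and let $\chi _i,
\sigma _i$ $(i=1,\ldots ,k)$ be integers such that $\chi _i+\sigma _i$
is independent of $i$ modulo 4. For every sufficiently large integer $m$
there is a contact structure on a hyperbolic 3-manifold $Y$ which has
Stein fillings $X_1,\ldots ,X_k$ with
$$\pi _1(X_i)\cong G_i,\qquad \chi (X_i)=\chi _i+m,\qquad
\sigma (X_i)=\sigma _i,$$
and such that every exact filling of $Y$ is equivalent to one of the
$X_i$.
\end{theorem}

\begin{remark}
Some shift of the Euler characteristic is unavoidable, because a Stein
domain satisfies $\chi \geq 1-b_1+\vert \sigma \vert$. The theorem shows
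in particular that every nonempty finite set of finitely presented groups
is the complete list of fundamental groups of the Stein fillings of some
contact 3-manifold.
\end{remark}

The difficulty in these statements lies in excluding unwanted fillings.
We use the following terminology. A {\em Stein cobordism\/} is a
cobordism built from Weinstein 1- and 2-handles. Attached to an exact or
Stein filling of its lower end, it gives a filling of the same kind of its
upper end \cite{CE}.

\begin{definition}
A family of Stein cobordisms $C_i$ from $Y_i$ to $Y$ is {\em
exhaustive\/} if every exact filling of $Y$ is equivalent to $W\cup C_i$
for some $i$ and some exact filling $W$ of $Y_i$. The family may consist
of a single cobordism.
\end{definition}

Both theorems will be deduced from the next one, which makes no
assumption on the contact manifolds involved.

\begin{theorem}\label{union}
For any two contact 3-manifolds $Y_1$ and $Y_2$ there is a residue class
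$\rho$ modulo 4 with the following property. For every $\tau \in \rho$
there are a contact 3-manifold $Y$ and Stein cobordisms $C_i$ from $Y_i$
to $Y$ $(i=1,2)$ such that
\begin{itemize}
\item[(a)] the family $\{ C_1,C_2\}$ is exhaustive;
\item[(b)] the maps $\pi _1(Y_i)\to \pi _1(C_i)$ are isomorphisms;
\item[(c)] $\chi (C_1)=\chi (C_2)$ and $\sigma (C_1)-\sigma (C_2)=\tau$.
\end{itemize}
If $Y_1$ and $Y_2$ have exact fillings with the same value of $\chi
+\sigma$ modulo 4, then $0\in \rho$.
\end{theorem}

\noindent
This also gives information on infinite geographies.

\begin{corollary}\label{closure}
The collection of the sets $\Geo _{ex}(Y,\xi )$ is closed under all
translations of $\bfz ^2$. It is also closed under those finite unions on
which $\chi +\sigma$ is constant modulo 4.
\end{corollary}

\begin{remarks}
\begin{enumerate}
\item Lazarev \cite{La} proved that finitely many contact manifolds are
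always Stein cobordant to a common one. His construction gives no
control over the other fillings of the common upper end. The main new point in
Theorem~\ref{union} is property (a).
\item Our analytic input is the splitting of fillings along spheres, due
to Eliashberg \cite{E2}, and along mixed tori, due to Christian and Menke
\cite{CM}. The case $k=1$ of Theorem~\ref{groups} is a direct consequence
of their work. Mixed tori with several possible splittings were used for
surgeries on chains of knots by Etnyre--Roy \cite{ER} and Christian--Li
\cite{CL}. We use such tori as binary switches, and couple the switches
through overtwisted manifolds so that only two of their joint positions
survive. The coupling is in the spirit of the constraint logic of Hearn
and Demaine \cite{HD}.
\item We do not solve Problem~\ref{prob} for infinite sets. Nor does the
method compute the fillings of a manifold given in advance. In particular
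it does not decide the conjecture of \cite{S1} that all Stein fillings of
$-\Sigma (2,3,11)$ are diffeomorphic.
\end{enumerate}
\end{remarks}

Section~\ref{back} collects the results we quote. The switches are
constructed in Section~\ref{switch}, and Theorem~\ref{union} is proved in
Section~\ref{unions}. The last section contains the proofs of
Theorems~\ref{main} and~\ref{groups} and of Corollary~\ref{closure}.

\section{Contact topological background}
\label{back}

Both $\chi$ and $\sigma$ are additive when 4-manifolds are glued along
closed 3-manifolds. We will use this without further mention.

\begin{lemma}\label{cong}
If $W$ and $W'$ are exact fillings of the same contact 3-manifold, then
$\chi (W)+\sigma (W)\equiv \chi (W')+\sigma (W')\pmod 4$.
\end{lemma}
\begin{proof}
Close up both fillings with the same symplectic cap \cite{EH2}. For a
closed almost complex 4-manifold, $\chi +\sigma$ is divisible by 4.
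\end{proof}

For convex surfaces and basic slices we refer to \cite{H}. A Legendrian
knot $K$ in a contact 3-manifold $M$ has a standard neighborhood $\nu
(K)$, whose boundary is convex with two dividing curves. Let $\mu$ be the
meridian and $\lambda$ the longitude given by the contact framing, so that
the dividing curves are parallel to $\lambda$. Put
$$m_j=\mu +j\lambda \qquad (j\in \bfz ).$$
For each $j$ there is a unique tight solid torus with meridian $m_j$ and
these dividing curves. If we put it in place of $\nu (K)$, we get $M$ back
for $j=0$, the {\em Legendrian surgery\/} $M(K)$ for $j=-1$, and the {\em
contact $(+1)$-surgery\/} for $j=1$. The Legendrian core of the new solid
torus is the {\em dual knot\/} $K^*$. The two surgeries cancel each other
when the second is performed on the dual knot of the first.

We call a Legendrian link {\em stabilized\/} if it arises from another
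Legendrian link by stabilizing each component once, with either sign. If
$K$ is a stabilization of $K_0$, then $\nu (K_0)-\nu (K)$ is a basic
slice. Its outer dividing curves are parallel to $m_1$, and it contains
convex tori of all the slopes $m_j$ with $j\geq 1$. The two signs of the
stabilization give the two basic slices with these boundary slopes
\cite{EH1}. A knot is {\em doubly stabilized\/} if it has the form
$S_+S_-(K_0)$.

A {\em round handle\/} $S^1\times D^1\times D^2$ can be attached
symplectically along any two disjoint oriented Legendrian knots, using
their contact framings. It is the union of a Weinstein 1-handle and a
Weinstein 2-handle \cite{Ad, Av}, and so it gives a Stein cobordism with
$\chi =0$. On the boundary it removes the standard neighborhoods of the
two knots and glues the resulting tori, matching meridians with meridians
and dividing curves with dividing curves.

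Now let $T\subset Y$ be a convex torus with two dividing curves of class
$\lambda$. Complete $\lambda$ to a basis $(\mu ,\lambda )$ of $H_1(T;\bfz
)$ and define $m_j$ as above. For $q-p\geq 2$, we say that $T$ is {\em
mixed of type $(p,q)$\/} if it is the common boundary of two basic slices
of opposite signs, of which one ends at slope $m_q$ and contains the
slopes $m_j$ with $j\geq q$, while the other ends at slope $m_p$ and
contains the slopes $m_j$ with $j\leq p$. The {\em splitting\/} $Y_{[j]}$
is obtained by cutting $Y$ along $T$ and filling both sides with the tight
solid torus of meridian $m_j$. A round handle attached along the two cores
leads from $Y_{[j]}$ back to $Y$. We will split only along nonseparating
tori, so that $Y_{[j]}$ is connected.

\begin{theorem}[\cite{Gr, E2}; see also \cite{CE, CM2}]\label{sphere}
Every exact filling of the standard $S^3$ is equivalent to $D^4$. The
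cobordism from $Y$ to $Y\# (S^1\times S^2)$ given by a Weinstein 1-handle
is exhaustive. \qed
\end{theorem}

\begin{theorem}[\cite{CM}]\label{torus}
(a) If $T\subset Y$ is mixed of type $(p,q)$, then the round handle
cobordisms from the splittings $Y_{[j]}$ with $p<j<q$ to $Y$ form an
exhaustive family.

\noindent
(b) The cobordism given by a Weinstein 2-handle attached along a doubly
stabilized knot is exhaustive. \qed
\end{theorem}

\begin{remark}
In \cite{CM} the three slopes are normalized to $s_0=-1$, $s_1=\infty$
and $s_2=q-p-1$, and the possible splitting slopes are $0,\ldots ,s_2-1$.
The splitting theorems are proved by cutting the filling along a properly
embedded ball or solid torus bounded by the given sphere or torus. This is
why they hold relative to the boundary, as stated here. The refinement
plays no role for $\chi$ and $\sigma$. We need it only to count fillings
and to compute their fundamental groups.
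\end{remark}

Exhaustive families can be composed. That is, if $\{ C_i\}$ is exhaustive
and we choose an exhaustive family ending at the lower end of each $C_i$,
then the compositions form an exhaustive family. A cobordism with
overtwisted lower end can be deleted from an exhaustive family, since
overtwisted manifolds have no fillings \cite{Gr, E2}.

Finally we recall the homotopy theory of plane fields \cite{G}. The group
$\bfz$ acts transitively on the homotopy classes of plane fields which
induce a given spin$^c$ structure. On $S^3$ the homotopy classes are
labelled by the integer $d=d_3+\frac12$, which vanishes for the standard
contact structure. Connected sum with the class labelled by $d$ realizes
the action of $d$. We combine this with the following two results.

\begin{theorem}[\cite{E1}]\label{ot}
Overtwisted contact structures which are homotopic as plane fields are
isotopic. \qed
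\end{theorem}

For an oriented Legendrian link $\Lambda \subset S^3$, let $X_\Lambda$ be
the 4-manifold obtained by attaching 2-handles to $D^4$ along $\Lambda$
with framings $\tb +1$. Let $n(\Lambda )$ be the number of components and
put $s(\Lambda )=\sigma (X_\Lambda )$. Let $c\in H^2(X_\Lambda ;\bfz )$
be the class which evaluates on each handle as the rotation number of its
attaching circle.

\begin{theorem}[\cite{DGS}]\label{dgs}
Suppose that all components of $\Lambda$ have $\tb <0$. The spin$^c$
structure of the contact $(+1)$-surgery on $\Lambda$ is the restriction of
the spin$^c$ structure on $X_\Lambda$ with first Chern class $c$. If
$\partial X_\Lambda$ is diffeomorphic to $S^3$, then the invariant $d$ of
the surgery is
$$d(\Lambda )=\textstyle\frac14\big( c^2-3s(\Lambda )+2n(\Lambda )\big) .
\eqno\qed$$
\end{theorem}

\section{Switches and stabilized links}
\label{switch}

Let ${\cal K}$ be a stabilized link in a contact 3-manifold $M$, and
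suppose that its components are grouped into pairs. A {\em selection\/} is
a sublink $S\subset {\cal K}$ containing exactly one knot of each pair.
We write $E_S$ for the trace of Legendrian surgery on $S$. It is a
cobordism from $M$ to $M(S)$.

\begin{proposition}\label{xor}
The boundary tori of $M-\nu ({\cal K})$ can be glued in the given pairs
to form a contact 3-manifold $Y$ with the following properties.
\begin{itemize}
\item[(1)] For every selection $S$ there is a Stein cobordism $H_S$ from
$M(S)$ to $Y$. It has one round handle for each pair, attached along the
dual of the selected knot and along the unselected knot.
\item[(2)] The family of all the $H_S$ is exhaustive.
\item[(3)] The number $\sigma (E_S)+\sigma (H_S)$ is independent of $S$.
\end{itemize}
\end{proposition}
\begin{proof}
Consider a pair $\{ K,K'\}$, with meridians $\mu ,\mu '$ and contact
longitudes $\lambda ,\lambda '$. For $\epsilon =\pm 1$ let $\phi _\epsilon
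\colon \partial \nu (K)\to \partial \nu (K')$ be the orientation reversing
map with
$$\phi _\epsilon (\lambda )=\epsilon \lambda ',\qquad
\phi _\epsilon (\mu )=-\epsilon (\mu '-\lambda ').$$
It matches the dividing sets. After composing with a translation which
exchanges the two dividing curves, if necessary, it also matches the
coorientations. Hence the contact structures glue, and the two tori become
a nonseparating convex torus $T$. Notice that
\begin{equation}\label{slopes}
\phi _\epsilon (m_j)=-\epsilon \, m'_{-1-j}.
\end{equation}

Since $K$ is stabilized, on its side of $T$ there is a basic slice which
ends at $m_1$ and contains the slopes $m_j$ with $j\geq 1$. Since $K'$ is
stabilized, (\ref{slopes}) shows that on the other side there is a basic
slice which ends at $m_{-2}$ and contains the slopes $m_j$ with $j\leq
-2$. Replacing $\epsilon$ by $-\epsilon$ composes the gluing with
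$-\mathrm{id}$. This negates the relative Euler class of the second slice,
and so changes its sign. We choose $\epsilon$ so that the two signs are
opposite. Then $T$ is mixed of type $(-2,1)$. Doing this for every pair we
get $Y$. The basic slices belonging to different knots are disjoint.

The only integers strictly between $-2$ and $1$ are $-1$ and $0$. By
(\ref{slopes}), splitting with slope $m_{-1}$ fills the side of $K$ along
$m_{-1}$ and the side of $K'$ along $m'_0$. In other words it performs
Legendrian surgery on $K$ and restores $K'$. Splitting with slope $m_0$
restores $K$ and performs Legendrian surgery on $K'$. The splittings along
all the tori are therefore the manifolds $M(S)$, and this gives (1).
Splitting along one torus does not affect the basic slices next to the
others. So we can apply Theorem~\ref{torus}(a) to the tori one after the
other, and (2) follows.

For (3) we build a smooth cobordism $Z$ which does not depend on $S$. For
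each pair, attach a round handle to $M\times [0,1]$ along $K$ and $K'$,
identifying $\lambda$ with $\epsilon \lambda '$. Then attach a 2-handle
along a curve of class $\lambda$ on the resulting torus, with framing $-1$
relative to that torus. This curve can be pushed off the torus to either
side. If we push it to the side of $K$, it becomes the contact push-off of
$K$, and the 2-handle can be attached before the round handle. Its effect
is Legendrian surgery on $K$. After the surgery, the original copy of $K$
is the core of the new solid torus and its framing is still $\lambda$. So
the round handle is now attached along $K^*$ and $K'$, as in $H_S$. The
same applies with the roles of $K$ and $K'$ exchanged. Pushing each curve
towards the selected knot, we see that $Z$ is diffeomorphic to $E_S\cup
H_S$ for every $S$.
\end{proof}

To apply the proposition we need stabilized links for which few
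selections give fillable manifolds. They are supplied by the next lemma.

\begin{lemma}\label{dual}
Let $\Lambda$ be a nonempty stabilized link in a contact 3-manifold $Y$.
Let $N$ be the result of contact $(+1)$-surgery on $\Lambda$, and let
$L\subset N$ be the dual link. Then $L$ is stabilized and $N(L)=Y$.
Moreover $N(L_0)$ is overtwisted for every proper sublink $L_0\subset L$,
including the empty one.
\end{lemma}
\begin{proof}
Let $K$ be a component of $\Lambda$. Next to $\nu (K)$ there is a basic
slice with outer slope $m_1$, and $m_1$ is the meridian after the surgery.
So a Legendrian divide on the outer torus bounds an overtwisted disk in
the surgered solid torus. This disk is not affected by what happens to
the other components. Since $N(L_0)$ is the $(+1)$-surgery on a nonempty
sublink of $\Lambda$, it is overtwisted.

The same basic slice contains a convex torus with two dividing curves of
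slope $m_2$. The layer between $\partial \nu (K)$ and this torus is again
a basic slice. As $m_2=m_1+\lambda$ and $m_1$ is the meridian of $K^*$,
this layer is one of the two basic slices which exhibit $K^*$ as a
stabilization. The layers of different components are disjoint, so $L$ is
stabilized. The equality $N(L)=Y$ is the cancellation of the two
surgeries.
\end{proof}

\begin{remark}\label{position}
Two stabilized links in the same manifold can be moved by separate
Legendrian isotopies so that their union is a stabilized link. Indeed, we
can make their destabilizations disjoint by general position and then
stabilize in small balls.

For two knots in a homology sphere we can also arrange that the linking
number vanishes. A contact isotopy in the complement of the first
destabilized knot brings a short arc of the second one next to it, with
either orientation. Pushing this arc through the first knot changes the
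linking number by $+1$ or by $-1$, as we wish. None of these moves changes
the results of surgeries on either of the two links alone.
\end{remark}

In the rest of this section we show that any two contact manifolds lead,
in the manner of Lemma~\ref{dual}, to the same overtwisted manifold.

We use the following form of blowing up. Let $X$ be the 2-handlebody given
by a link in $S^3$ with components $K_j$ and framings $f_j$. Add $p_j$
meridians of framing $-1$ to $K_j$, and lower its framing to $f_j-p_j$.
The new diagram describes a blow-up of $X$. In it, the generator of
$H_2(X;\bfz )$ corresponding to $K_j$ is
$$h_j=[K_j]+\sum _e\lk (K_j,e)[e],$$
where $e$ runs over the meridians of $K_j$. We realize each meridian as a
once stabilized Legendrian unknot. Then $\tb +1=-1$, and the rotation
number is $+1$ or $-1$ at our choice. If $K_j$ is realized with $\tb
=f_j-p_j-1$ and rotation number $r_j$, then
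\begin{equation}\label{eval}
c(h_j)=r_j+(\mbox{a sum of $p_j$ terms $\pm 1$, with signs at our choice}).
\end{equation}

\begin{lemma}\label{spinc}
For every contact 3-manifold $(Y,\xi )$ there is a stabilized link in
$S^3$ whose contact $(+1)$-surgery is $Y$, equipped with a contact
structure inducing the same spin$^c$ structure as $\xi$.
\end{lemma}
\begin{proof}
Write $Y=\partial X$ for a 2-handlebody $X$ as above. The spin$^c$
structure of $\xi$ extends over $X$. The first Chern class of an extension
takes values $r_j\equiv f_j\pmod 2$ on the generators. Choose a Legendrian
representative of the link. If the $p_j$ are even and large, we can
stabilize each $K_j$, at least once, so that it has $\tb =f_j-p_j-1<0$
and rotation number $r_j$. (The parity is right, since $\tb +r_j$ is odd.)
Let the signs in (\ref{eval}) cancel. Then $c$ restricts on $X$ to the
chosen Chern class. Since $X$ is simply connected, this class determines
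the spin$^c$ structure, and Theorem~\ref{dgs} finishes the proof.
\end{proof}

Next we blow up a single unknot of framing $f=\pm 1$, using $p$
meridians. The resulting surgery gives $S^3$. With $r=c(h)$ we have
$n=p+1$, $s=f-p$ and $c^2=fr^2-p$. Theorem~\ref{dgs} gives the following
four stabilized links.
$$\begin{array}{c|rrr|c|rrr}
 & f & p & r & (\tb ,\mathrm{rot})\mbox{ of the central unknot} & n & s & d\\ \hline
U_1 & -1 & 0 & 1 & (-2,1) & 1 & -1 & 1\\
U_2 & -1 & 1 & 3 & (-3,2) & 2 & -2 & 0\\
U_3 & -1 & 2 & 5 & (-4,3) & 3 & -3 & -3\\
U_4 & 1 & 2 & 1 & (-2,1) & 3 & -1 & 2
\end{array}$$
The numbers $n,s,d$ are additive under split union. So the split union
$U_5=U_1\sqcup U_3\sqcup U_4$ has $(n,s,d)=(7,-5,0)$.

A Legendrian link in $S^3$ can be placed in a Darboux ball of any contact
manifold. Surgery on it then amounts to a connected sum.

\begin{proposition}\label{common}
For any contact 3-manifolds $(Y_1,\xi _1)$ and $(Y_2,\xi _2)$ there is a
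residue class $\rho$ modulo 4 with the following property. For every $\tau
\in \rho$ there are stabilized links $\Lambda _i$ in Darboux balls of
$Y_i$ $(i=1,2)$ such that
\begin{itemize}
\item the $(+1)$-surgeries on $\Lambda _1\subset Y_1$ and on $\Lambda
_2\subset Y_2$ are contactomorphic;
\item $n(\Lambda _1)$ and $n(\Lambda _2)$ are equal and odd;
\item $s(\Lambda _1)-s(\Lambda _2)=\tau$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\Lambda _1\subset Y_1$ be the link which Lemma~\ref{spinc} provides
for $Y_2$, and let $\Lambda _2\subset Y_2$ be the one it provides for
$Y_1$. Both surgeries give $Y_1\# Y_2$, with the spin$^c$ structure of
$\xi _1\# \xi _2$. Hence the two plane fields differ by the action of an
integer. By adding split copies of $U_1$ to one of the links we make them
homotopic.

From now on we add only split copies of $U_2$ and $U_5$. These have $d=0$,
so they do not change the homotopy classes. Using $U_5$ we make both
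numbers of components odd, and using $U_2$ we make them equal. Let $\rho$
be the class of $s(\Lambda _1)-s(\Lambda _2)$ at this stage. Two copies of
$U_5$ have $(n,s)=(14,-10)$, while seven copies of $U_2$ have
$(n,s)=(14,-14)$. By adding the former to one link and the latter to the
other, we can change $s(\Lambda _1)-s(\Lambda _2)$ by $4$ or by $-4$
without spoiling the other properties. In this way we reach any $\tau \in
\rho$. The two surgeries are overtwisted by Lemma~\ref{dual}, hence
isotopic by Theorem~\ref{ot}.
\end{proof}

\section{The union of two sets of fillings}
\label{unions}

We will apply Proposition~\ref{xor} to a connected sum of overtwisted
manifolds of three kinds. Fix $\tau \in \rho$ and links $\Lambda _1,
\Lambda _2$ as in Proposition~\ref{common}, each with $n$ components.
Let $\zeta$ denote the overtwisted contact structure on $S^3$ with $d=1$.
In each of the three cases below we use Lemma~\ref{dual} to produce two
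stabilized links, and Remark~\ref{position} to make their union
stabilized.

\medskip
\noindent {\bf The manifold $N$.} This is the common result of the
$(+1)$-surgeries on $\Lambda _1$ and $\Lambda _2$. It contains the dual
links $L=L_1\cup \cdots \cup L_n$ and $L'=L'_1\cup \cdots \cup L'_n$, with
$$N(L)=Y_1,\qquad N(L')=Y_2 .$$
Surgery on a proper sublink of $L$, or on a proper sublink of $L'$, gives
an overtwisted manifold.

\medskip
\noindent {\bf The manifold $P$.} The knot $U_1$ has $d=1$. So does the
$n$-component link made of $U_1$ and $(n-1)/2$ split copies of $U_2$. By
Theorem~\ref{ot} the $(+1)$-surgery on either of them is $P=(S^3,\zeta )$.
Thus $P$ contains a knot $a$ and a link $b=b_1\cup \cdots \cup b_n$ such
that $P(a)$ and $P(b)$ are both the standard $S^3$. Surgery on a proper
sublink of $b$ gives an overtwisted manifold.

\medskip
\noindent {\bf The manifold $R$.} The standard $S^1\times S^2$ is the
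$(+1)$-surgery on the unknot with $\tb =-1$. Let $x$ be a meridian of this
unknot, stabilized once so that $\tb (x)=-2$. It generates $\pi
_1(S^1\times S^2)$. Performing $(+1)$-surgery on $x$ as well, we get
$S^3$. The linking matrix is $\left[ {0\atop 1}\ {1\atop -1}\right]$ and
the rotation numbers are $(0,\pm 1)$. Hence $c^2=0$ and $s=0$, and
Theorem~\ref{dgs} gives $d=1$. So the result is again $R=(S^3,\zeta )$.
Let $u\subset R$ be the dual of $x$, and let $v\subset R$ be a copy of the
knot $a$. Then
$$R(u)=S^1\times S^2,\qquad u^*=x,\qquad R(v)=S^3,$$
with the standard contact structures. By Remark~\ref{position} we may
assume that $\lk (u,v)=0$. Consequently $v$ is null-homotopic in $R(u)$.

\medskip
The role of $P$ is to make $n$ switches move together. The role of $R$ is
to protect the fundamental group.

\begin{proof}[Proof of Theorem~\ref{union}]
Take two copies $P,P'$ of $P$ and $2n$ copies $R_j,R'_j$ $(j=1,\ldots
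,n)$ of $R$, and label their knots accordingly. Form the contact connected
sum
$$M=N\# P\# P'\# R_1\# \cdots \# R_n\# R'_1\# \cdots \# R'_n$$
by inserting the summands, away from their links, into disjoint Darboux
balls of a standard $S^3$. Let ${\cal K}\subset M$ be the union of all
the links. We group its components into the $4n+1$ pairs
$$\{ a,a'\} ,\qquad \{ L_j,u_j\} ,\quad \{ v_j,b_j\} ,\qquad
\{ L'_j,u'_j\} ,\quad \{ v'_j,b'_j\} \qquad (j=1,\ldots ,n).$$
Let $Y_0$ be the contact manifold which Proposition~\ref{xor} associates
to these data.

\medskip
\noindent {\em Step 1: only two selections give tight manifolds.} Suppose
that $M(S)$ is tight, so that all of its summands are tight. Assume first
that $a\in S$. Then $a'\notin S$, and the following conclusions are forced
in turn.
\begin{itemize}
\item The summand coming from $P'$ is a surgery on a sublink of $b'$. So
all the $b'_j$ are selected, and no $v'_j$ is.
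\item Since $R'_j$ is overtwisted, $u'_j$ must be selected. So no $L'_j$
is selected.
\item The summand coming from $N$ is now a surgery on a sublink of $L$. So
all the $L_j$ are selected, and no $u_j$ is.
\item Since $R_j$ is overtwisted, $v_j$ must be selected. So no $b_j$ is
selected.
\end{itemize}
Hence $S$ is the first of the two selections
$$S_1=\{ a,\ L_j,\ v_j,\ b'_j,\ u'_j\} ,\qquad
S_2=\{ a',\ L'_j,\ v'_j,\ b_j,\ u_j\} \qquad (j=1,\ldots ,n).$$
By symmetry, if $a'\in S$ then $S=S_2$. From the description of the
summands we read off that
$$M(S_i)=Y_i\# \, n(S^1\times S^2)\qquad (i=1,2).$$

\medskip
\noindent {\em Step 2: the cobordisms.} Let $F_i$ be the cobordism from
$Y_i$ to $M(S_i)$ made of $n$ Weinstein 1-handles. By
Theorem~\ref{sphere}, Proposition~\ref{xor} and Step 1, the two cobordisms
$F_i\cup H_{S_i}$ from $Y_i$ to $Y_0$ form an exhaustive family.

Fix a base point of $M$ outside all the summands. For each component $K$
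of ${\cal K}$, choose a path in $M-\nu ({\cal K})$ from the base point to
$\partial \nu (K)$ which enters only the summand containing $K$. For a
pair $e$ we may assume that the endpoints of its two paths are identified
in $Y_0$. The two paths then form a loop $\gamma _e\subset Y_0$. Choose a
Legendrian link in $Y_0$ whose components are freely homotopic to the
$\gamma _e$, and stabilize each component once with each sign. Let $D$ be
the trace of Legendrian surgery on this link, and let $Y$ be its upper
end. We define
$$C_i=F_i\cup H_{S_i}\cup D.$$
By Theorem~\ref{torus}(b) the cobordism $D$ is exhaustive. This proves
(a).

\medskip
\noindent {\em Step 3: fundamental groups.} By symmetry it is enough to
consider $C_1$. We have
$$\pi _1(F_1)=\pi _1(M(S_1))=\pi _1(Y_1)*\langle x_1\rangle *\cdots *
\langle x_n\rangle ,$$
where $x_j$ generates the fundamental group of the summand $R'_j(u'_j)$.
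The round handle of a pair $e$ adds the generator $t_e=[\gamma _e]$ and a
relation $t_e\kappa t_e^{-1}=(\kappa ')^{\pm 1}$. Here $\kappa$ and
$\kappa '$ are the classes of its two attaching knots, based by the chosen
paths. Each of them lies in the free factor belonging to its own summand.
The handles of $D$ kill the $t_e$. So $\pi _1(C_1)$ is the quotient of
$\pi _1(F_1)$ by the relations $\kappa =(\kappa ')^{\pm 1}$, one for each
pair. We go through the pairs.
\begin{itemize}
\item For $\{ a,a'\}$ and $\{ v_j,b_j\}$, both attaching knots lie in
summands diffeomorphic to $S^3$. The relation is trivial.
\item For $\{ L_j,u_j\}$, the knot $L_j^*$ is a component of $\Lambda _1$,
so it lies in a ball of $Y_1$. The knot $u_j$ lies in $R_j(v_j)=S^3$. The
relation is trivial.
\item For $\{ v'_j,b'_j\}$, the knot $v'_j$ is null-homotopic in
$R'_j(u'_j)$, and the dual of $b'_j$ lies in $P'(b')=S^3$. The relation is
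trivial.
\item For $\{ L'_j,u'_j\}$, the dual of $u'_j$ represents $x_j^{\pm 1}$,
and $L'_j$ represents an element of $\pi _1(Y_1)$. The relation expresses
$x_j$ as an element of $\pi _1(Y_1)$.
\end{itemize}
Thus the relations eliminate the generators $x_j$ and do nothing else.
This proves (b).

\medskip
\noindent {\em Step 4: characteristic numbers.} Counting handles gives
$\chi (C_i)=-n+0+(4n+1)$ for both values of $i$. Since $\sigma (F_i)=0$
and $D$ is common to the two cobordisms, Proposition~\ref{xor}(3) gives
$$\sigma (C_1)-\sigma (C_2)=\sigma (H_{S_1})-\sigma (H_{S_2})
=\sigma (E_{S_2})-\sigma (E_{S_1}).$$
The signature of $E_{S_i}$ is a sum of contributions from the summands of
$M$. Outside $N$, each of the two selections consists of one copy of $a$,
one copy of $b$, $n$ copies of $u$ and $n$ copies of $v$, all in different
summands. These contributions cancel in the difference. The part of
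$E_{S_i}$ over $N$ is the trace of the surgery on $\Lambda _i$, turned
upside down and with reversed orientation. It has signature $-s(\Lambda
_i)$. Therefore
$$\sigma (C_1)-\sigma (C_2)=s(\Lambda _1)-s(\Lambda _2)=\tau ,$$
which proves (c).

Finally, let $W_1$ and $W_2$ be exact fillings of $Y_1$ and $Y_2$ with the
same value of $\chi +\sigma$ modulo 4. Lemma~\ref{cong}, applied to the
fillings $W_1\cup C_1$ and $W_2\cup C_2$ of $Y$, shows that $\tau \equiv
0\pmod 4$. So $0\in \rho$.
\end{proof}

\section{Realizing finite geographies}
\label{real}

It remains to translate geographies and to make the boundary hyperbolic.

\begin{lemma}\label{shift}
For every contact 3-manifold $Y$ and every $(p,q)\in \bfz ^2$ there is an
exhaustive Stein cobordism $C$ from $Y$ to a hyperbolic 3-manifold, with
$\chi (C)=p$ and $\sigma (C)=q$. If $p\geq \vert q\vert +2$, we can also
require that $\pi _1(Y)\to \pi _1(C)$ be an isomorphism.
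\end{lemma}
\begin{proof}
The unknot and the positive torus knots $T_{2,5}$ and $T_{2,7}$ have
Legendrian representatives with $\tb =-1$, $3$ and $5$. After a double
stabilization, the framings of the corresponding Weinstein handles are
$-4$, $0$ and $2$. Attached in a Darboux ball, these handles give
cobordisms with $(\chi ,\sigma )=(1,-1)$, $(1,0)$ and $(1,1)$. They are
exhaustive by Theorem~\ref{torus}(b), and they do not change the
fundamental group.

If $p\geq \vert q\vert +2$, then $p-1\geq \vert q+1\vert$. So a
composition of such cobordisms has $(\chi ,\sigma )=(p-1,q+1)$. By Myers'
theorem \cite{My}, its upper end contains a null-homotopic knot with
hyperbolic complement. Make this knot Legendrian and stabilize it many
times with both signs. Its surgery framing is then very negative, and the
surgered manifold is hyperbolic by Thurston's Dehn surgery theorem
\cite{T}. This last handle is exhaustive, contributes $(1,-1)$, and does
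not change the fundamental group.

For arbitrary $(p,q)$, first attach $l$ Weinstein 1-handles, where
$p+l\geq \vert q\vert +2$. They form an exhaustive cobordism with $(\chi
,\sigma )=(-l,0)$. Then apply the previous case to $(p+l,q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
We use induction on $k$. For $k=1$, fix a presentation of $G_1$. Attach to
$D^4$ a Weinstein 1-handle for each generator. Then attach a Weinstein
2-handle for each relator, along a doubly stabilized knot representing it.
The result is a Stein domain with fundamental group $G_1$. By
Theorems~\ref{sphere} and~\ref{torus}(b) it is the only exact filling of
its boundary, up to equivalence. For every large $m$, Lemma~\ref{shift}
changes its characteristic numbers to $(\chi _1+m,\sigma _1)$ and makes
the boundary hyperbolic. The fundamental group and the uniqueness are
preserved.

Now let $k>1$. Choose an integer $m_0$ for which the theorem holds both
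for the first $k-1$ triples $(G_i,\chi _i,\sigma _i)$ and for the last
triple alone. Let $Y_1$ and $Y_2$ be the resulting contact manifolds, with
Stein fillings $W_1,\ldots ,W_{k-1}$ and $W_k$ respectively. All these
fillings have the same value of $\chi +\sigma$ modulo 4, so we can apply
Theorem~\ref{union} with $\tau =0$. We get a contact manifold whose exact
fillings are, up to equivalence, the Stein domains
$$W_1\cup C_1,\ \ldots ,\ W_{k-1}\cup C_1,\ W_k\cup C_2 .$$
By property (b) and van Kampen's theorem, their fundamental groups are
$G_1,\ldots ,G_k$. By property (c), their characteristic numbers are
$(\chi _i+m_1,\sigma _i+q)$, with integers $m_1$ and $q$ independent of
$i$. For $m\geq m_1+\vert q\vert +2$, Lemma~\ref{shift} applied to
$(m-m_1,-q)$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The congruence is necessary by Lemma~\ref{cong}. Conversely, suppose that
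the distinct points $(\chi _i,\sigma _i)$, $i=1,\ldots ,k$, of $A$ satisfy
it. Apply Theorem~\ref{groups} with trivial groups and some large $m$, and
then apply Lemma~\ref{shift} with $(p,q)=(-m,0)$. We obtain a contact
structure on a hyperbolic 3-manifold with $k$ Stein fillings, whose
characteristic numbers are the points of $A$. Every exact filling is
equivalent to one of these.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{closure}]
An exhaustive cobordism $C$ translates $\Geo _{ex}$ by $(\chi (C),\sigma
(C))$, so the first claim follows from Lemma~\ref{shift}. For the second
it suffices to consider two nonempty sets $\Geo _{ex}(Y_1)$ and $\Geo
_{ex}(Y_2)$ with the same residue of $\chi +\sigma$. Theorem~\ref{union}
with $\tau =0$ realizes a translate of their union, and the first claim
moves it back.
\end{proof}

\end{document}
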